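\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[a4paper]{geometry}

\def\le{\leqslant}
\def\ge{\geqslant}
\def\eps{\varepsilon}
\def\CC{\mathbb{C}}
\def\RR{\mathbb{R}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spn}{span}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\setlist[enumerate]{label=\textup{(\roman*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{On partitioning point sets in complex space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Much of real incidence geometry depends on cutting space into cells with hypersurfaces, which cannot be done over $\CC$. We prove that the polynomial partitioning theorem of Guth and Katz nevertheless holds in $\CC^d$. After removing the points on a complex hypersurface of degree at most $D$, any set of $n$ points splits into $O(D^d)$ parts of size $O(n/D^d)$, such that every $e$-dimensional variety of bounded degree meets $O(D^e)$ parts. We also prove a regularity lemma for algebraic relations on $\CC^d$, with the optimal exponent and no exceptional hypersurface.

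It follows that the real bounds for Zarankiewicz's problem hold for algebraic graphs over $\CC$ in all dimensions, as does the Guth--Katz bound for points and lines in three-space, with no loss in the exponents. We also give applications to complex circles. In place of topology, the proofs use radial isotropic position and the slow growth of Hilbert functions.
\end{abstract}

\section{Introduction}

\subsection{Background}

Green and Tao \cite{GT} showed that a large set in $\RR^2$ with few ordinary lines is close to a cubic curve. From this, Lin, Makhul, Nassajian Mojarrad, Schicho, Swanepoel and De Zeeuw \cite{L} derived a structure theorem for circles, and with it the extremal numbers of $3$-point and $4$-point circles. The conclusions of these theorems are algebraic, but the proofs depend on the regions into which real lines divide the plane. Over $\CC$ the structure problem is open. It is conjectured that the Fermat configurations are the only large non-collinear sets without ordinary lines, and Cohen \cite{Co} has confirmed this for sets close to a curve of bounded degree.

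The lack of regions is felt well before one reaches questions of structure. The standard way to study $n$ points in $\RR^d$ is to divide them into parts so that each curve or surface interacts with few parts. Matou\v sek \cite{Ma} showed that there is a partition into $r$ parts of about equal size such that each hyperplane crosses $O(r^{1-1/d})$ of them. Guth and Katz \cite{GK} used the cells of a hypersurface of degree $D$, and Tidor and Yu \cite{TY} developed this into an optimal regularity lemma for semialgebraic relations.

One can apply these results to $\CC^d$ by regarding it as $\RR^{2d}$. The difficulty is that the points may then lie on the real partitioning hypersurface, which says nothing about their position in the complex Zariski topology. For lines in $\CC^2$, the Szemer\'edi--Trotter bound was proved by T\'oth \cite{To} and by Zahl \cite{Za}, using long arguments specific to four real dimensions. Partitions of bounded degree give bounds that lose an $\eps$ in the exponent. This was done by Solymosi and Tao \cite{ST} for transversal varieties, by Sheffer, Szab\'o and Zahl \cite{SSZ} for curves in $\CC^2$, and by Sheffer and Zahl \cite{SZ} for lines in $\CC^3$. For general algebraic relations, such as those of Elekes and Szab\'o \cite{ES}, passing to real coordinates worsens the exponent by a fixed amount.

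We show that the partition theorems themselves hold over $\CC$, with the complex dimension in place of the real one. To our knowledge this was not known even in $\CC^2$. We do not prove the complex structure theorem for ordinary lines or circles. What we obtain for that problem is the ability to localise it, in Theorem~\ref{thm:circles}(ii).

\subsection{Results}

Throughout, $d\ge2$, and implicit constants may depend on the dimension. Our first result is the complex polynomial partitioning theorem.

\begin{theorem}[Polynomial partitioning]\label{thm:poly}
Let $P$ be a set of $n$ points in $\CC^d$, and let $D$ be a positive integer. There is a partition $P=P_0\cup P_1\cup\dots\cup P_t$ with $t=O(D^d)$ such that:
\begin{enumerate}
\item a non-zero polynomial in $\CC[x_1,\dots,x_d]$ of degree at most $D$ vanishes on $P_0$;
\item $|P_i|=O(n/D^d)$ for $1\le i\le t$;
\item every irreducible variety $V\subseteq\CC^d$ of dimension $e\ge1$ meets $O(D^e\deg V)$ of the sets $P_1,\dots,P_t$.
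\end{enumerate}
\end{theorem}

The second result has no exceptional set. We say that a polynomial \emph{crosses} a set if it vanishes at some but not all of its points.

\begin{theorem}[Regularity]\label{thm:reg}
Let $P$ be a set of $n$ points in $\CC^d$, let $s$ be an integer with $1\le s\le n$, and put $r=n/s$. Then $P$ can be partitioned into parts $P_i$ with $s\le|P_i|<2s$ such that, for all $k,b\ge1$, every polynomial on $(\CC^d)^k$ of degree at most $b$ crosses only
\[O_k\bigl(b\,r^{k-1/d}\bigr)\]
of the products $P_{i_1}\times\dots\times P_{i_k}$.
\end{theorem}

The case $k=1$ is the complex analogue of Matou\v sek's theorem. In general, $O_k((b/\eps)^d)$ parts suffice to make any polynomial of degree $b$ vanish everywhere or nowhere on all but an $\eps$-fraction of the products. Applying \cite{TY} in $\RR^{2d}$ gives the exponent $2d$ instead. The exponents in both theorems are best possible.

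A bipartite graph between $P\subset\CC^{d_1}$ and $Q\subset\CC^{d_2}$ is \emph{algebraic of complexity $b$} if adjacency of $p$ and $q$ is a Boolean combination of at most $b$ equations $f(p,q)=0$, each of degree at most $b$.

\begin{theorem}[Algebraic graphs]\label{thm:zar}
Let $d_1,d_2\ge2$. An algebraic graph of complexity $b$ between $m$ points of $\CC^{d_1}$ and $n$ points of $\CC^{d_2}$ that contains no $K_{t,t}$ has
\[O_{b,t}\Bigl(m^{\frac{d_2(d_1-1)}{d_1d_2-1}}\,n^{\frac{d_1(d_2-1)}{d_1d_2-1}}+m+n\Bigr)\]
edges.
\end{theorem}

For semialgebraic graphs in $\RR^{d_1}\times\RR^{d_2}$, this bound was proved by Fox, Pach, Sheffer, Suk and Zahl \cite{F} with an $\eps$ in the exponent, which was removed in \cite{TY}. When $d_1=d_2=d$ and $m=n$, the bound is $O(n^{2-2/(d+1)})$. By comparison, real coordinates give $O(n^{2-2/(2d+1)})$, and the bound that holds over every field is $O(n^{2-1/d})$ \cite{MST}. The case $d_1=d_2=2$ contains the theorem of T\'oth and Zahl, which we do not assume.

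\begin{theorem}[Lines in three-space]\label{thm:lines}
Given $m$ points and $n$ lines in $\CC^3$, with at most $B$ of the lines in any plane, the number of incidences is
\[O\bigl(m^{1/2}n^{3/4}+m^{2/3}n^{1/3}B^{1/3}+m+n\bigr).\]
\end{theorem}

This is the bound that Guth and Katz proved over $\RR$. Over $\CC$, weaker forms are in \cite{Ko,SZ}.

Finally we return to circles. A \emph{circle} in $\CC^2$ is an irreducible curve $x^2+y^2+a_1x+a_2y+a_3=0$. A \emph{$4$-point circle} of $P$ contains exactly four points of $P$, and a \emph{$3$-point line} contains exactly three.

\begin{theorem}[Circles]\label{thm:circles}
Let $P$ be a set of $n$ points in $\CC^2$.
\begin{enumerate}
\item For $k\ge3$, the number of circles with at least $k$ points of $P$ is $O(n^3/k^5+n/k)$.
\item For each $\delta>0$ there is a $c>0$, depending only on $\delta$, such that the following holds whenever $1/c\le N\le n$. If $P$ has at least $\delta n^3$ $4$-point circles, then some $N$ points of $P$ contain the quadruples of at least $cN^3$ of them. If $P$ has at least $\delta n^2$ $3$-point lines, then some $N$ points contain the triples of at least $cN^2$ of them.
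\end{enumerate}
\end{theorem}

Part (i) removes the $\eps$ from the bound for circles in \cite{SSZ}. By part (ii), every complex set that is within a constant factor of extremal for either orchard problem contains such sets of every smaller size.

The parts in our theorems are found as follows. We map $P$ into a Hermitian space by all monomials of degree at most $D$, and change coordinates so that the resulting unit vectors are evenly spread. Their tensor powers span only a few times as many dimensions as the vectors themselves, and this forces the vectors to gather in tight clusters. A variety spans a small subspace, so it can meet only a few clusters.

The change of coordinates is due to Barthe \cite{Ba} and Forster \cite{Fo}. Scaling arguments of this kind were used for Sylvester--Gallai problems by Dvir, Saraf and Wigderson \cite{DSW}, and recently, together with moment estimates, by de Borbon and Panov \cite{BP} and by Kroeker and Lund \cite{KL}. The inequality we use for tensor powers is Welch's \cite{We}. The clustering is a finite analogue of the concentration of Bergman kernels, and our vectors correspond to the balanced embeddings of K\"ahler geometry \cite{Do}. The new step is to work in high degree and to compare Welch's inequality with the growth of the Hilbert function.

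Section~\ref{sec:hilbert} contains the algebraic estimates and the change of coordinates, and Section~\ref{sec:clusters} produces the clusters. Section~\ref{sec:constr} gives examples showing that the partitions are optimal. Theorems~\ref{thm:poly} and~\ref{thm:reg} are proved in Section~\ref{sec:partition}, and the other three theorems in Section~\ref{sec:incidence}.

\section{Hilbert functions and balancing}\label{sec:hilbert}

\subsection{Hilbert functions}

For $Y\subseteq\CC^d$, let $F_Y(D)$ be the space of functions on $Y$ that are restrictions of polynomials of degree at most $D$, and let $h_Y(D)$ be its dimension. For $D<0$ we take $F_Y(D)=0$. Let $\nu_D(y)$ be the vector of all monomials in $y$ of degree at most $D$. Then
\[h_Y(D)=\dim\spn\{\nu_D(y):y\in Y\}\le\binom{D+d}{d}\le(D+1)^d.\]
In particular, $h_Y(D)$ is monotone and subadditive in $Y$. The coordinates of $\nu_D(y)^{\otimes j}$ are the monomials of degree at most $jD$, with repetitions, so these tensors span a space of dimension $h_Y(jD)$.

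We use Chardin's bound \cite{Ch}: if $V\subseteq\CC^d$ is irreducible of dimension $e$, then
\begin{equation}\label{eq:chardin}
h_V(D)\le\deg V\binom{D+e}{e}\le(D+1)^e\deg V.
\end{equation}
The following growth estimates are standard. They hold for every set, however it is distributed among subvarieties.

\begin{lemma}[Growth]\label{lem:growth}
For $Y\subseteq\CC^d$ and integers $D\ge0$ and $j,b\ge1$, we have
\[h_Y(jD)\le j^dh_Y(D)\qquad\text{and}\qquad h_Y(D-b)\ge\Bigl(1-\frac{db}{D+1}\Bigr)h_Y(D).\]
\end{lemma}

\begin{proof}
Order the monomials by degree, and then lexicographically. Call a monomial \emph{standard} if its restriction to $Y$ is not a linear combination of earlier ones. The standard monomials of degree at most $D$ form a basis of $F_Y(D)$, and every divisor of a standard monomial is standard.

Let $e\ge1$. A standard monomial $x^\alpha$ of degree $e$ gives $e$ pairs $(x^\alpha/x_i^a,\,i)$, where $1\le i\le d$ and $1\le a\le\alpha_i$. Each pair consists of a standard monomial of degree less than $e$ and an index, and it determines $\alpha$. Hence
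\[e\bigl(h_Y(e)-h_Y(e-1)\bigr)\le d\,h_Y(e-1).\]
This says that $h_Y(e)/\binom{e+d}{d}$ is non-increasing in $e$. Therefore
\[h_Y(jD)\le h_Y(D)\prod_{i=1}^d\frac{jD+i}{D+i}\le j^dh_Y(D),\]
and for $b\le D$,
\[h_Y(D-b)\ge h_Y(D)\prod_{i=1}^d\Bigl(1-\frac{b}{D+i}\Bigr)\ge\Bigl(1-\frac{db}{D+1}\Bigr)h_Y(D).\]
For $b>D$ the second assertion is trivial.
\end{proof}

Next we show that the points on a hypersurface and the points off it span nearly independent subspaces. We state this for products. Let $Y_1,\dots,Y_k\subset\CC^d$ be finite and non-empty, let $D_1,\dots,D_k\ge0$, and put $Y=Y_1\times\dots\times Y_k$. For $Z\subseteq Y$, define
\[\rho(Z)=\dim\spn\{\nu_{D_1}(y_1)\otimes\dots\otimes\nu_{D_k}(y_k):(y_1,\dots,y_k)\in Z\}.\]
Thus $\rho(Y)=\prod_ih_{Y_i}(D_i)$.

\begin{lemma}[Separation]\label{lem:sep}
Let $Z$ be the zero set in $Y$ of a polynomial $f$ of degree at most $b$, and put $\theta=\sum_{i=1}^kdb/(D_i+1)$. Then
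\[\rho(Z)+\rho(Y\setminus Z)-\rho(Y)\le\theta\rho(Y).\]
\end{lemma}

\begin{proof}
Consider the spaces $F=\bigotimes_iF_{Y_i}(D_i)$ and $F'=\bigotimes_iF_{Y_i}(D_i-b)$ of functions on $Y$. The restriction of $F$ to any $W\subseteq Y$ has dimension $\rho(W)$. By Lemma~\ref{lem:growth}, $F'$ has codimension at most $\theta\rho(Y)$ in $F$. So the restriction of $F'$ to $Y\setminus Z$ has dimension at least $\rho(Y\setminus Z)-\theta\rho(Y)$.

The space $fF'$ has the same dimension as this restriction. It is contained in $F$, and its members vanish on $Z$. Hence $\rho(Y)-\rho(Z)\ge\rho(Y\setminus Z)-\theta\rho(Y)$.
\end{proof}

\subsection{Balancing}

\begin{definition}
A finite non-empty set $Y\subset\CC^d$ is \emph{$\sigma$-sparse in degree $D$} if $|Y'|\le\sigma h_{Y'}(D)$ for every $Y'\subseteq Y$.
\end{definition}

\begin{definition}
A \emph{model} of $Y$ in degree $D$ is a family of unit vectors $u_y\in\CC^{h_Y(D)}$, $y\in Y$, that is a limit of families of the form $c_yA\nu_D(y)$, where $A$ is linear and the $c_y$ are scalars.
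\end{definition}

Rank does not increase under linear maps, rescaling or limits. So every model satisfies
\begin{equation}\label{eq:model}
\dim\spn\{u_y^{\otimes j}:y\in Y'\}\le h_{Y'}(jD)\qquad(Y'\subseteq Y,\ j\ge1).
\end{equation}
For the same reason, given models of $Y_1,\dots,Y_k$, the tensors $u_{y_1}\otimes\dots\otimes u_{y_k}$ with $(y_1,\dots,y_k)\in Z$ span at most $\rho(Z)$ dimensions.

The next proposition is a form of the theorem of Barthe and Forster; compare \cite[Lemma~2.1]{KL}. We include the short variational proof. For Hermitian matrices, $S\preceq T$ means that $T-S$ is positive semidefinite.

\begin{prop}\label{prop:balance}
If $Y$ is $\sigma$-sparse in degree $D$, then it has a model in degree $D$ with
\begin{equation}\label{eq:balanced}
\sum_{y\in Y}u_yu_y^*\preceq\sigma I.
\end{equation}
If also $|Y|=\sigma h_Y(D)$, then equality holds in \eqref{eq:balanced}.
\end{prop}

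\begin{proof}
Identify the span of the vectors $v_y=\nu_D(y)$ with $\CC^{h_Y(D)}$, and fix $\tau>\sigma$. For $t\in\RR^Y$ put
\[M(t)=I+\sum_ye^{t_y}v_yv_y^*,\qquad\Phi(t)=\log\det M(t)-\frac1\tau\sum_yt_y.\]
By the Cauchy--Binet formula, $\det M(t)$ is the sum over all $S\subseteq Y$ of $\prod_{y\in S}e^{t_y}$ times the Gram determinant of $(v_y)_{y\in S}$. Hence there is a constant $C$, independent of $t$, such that
\[\log\det M(t)\ge\sum_{y\in S}t_y-C\]
whenever the vectors $(v_y)_{y\in S}$ are independent.

Choose $S$ greedily from the points with $t_y>0$, in decreasing order of $t_y$. For each $a\ge0$, the set $S$ contains $h_{Y_a}(D)\ge|Y_a|/\sigma$ points of $Y_a=\{y:t_y>a\}$. Integrating over $a$ gives $\sum_{y\in S}t_y\ge\sigma^{-1}\sum_y\max(t_y,0)$. Therefore
\[\Phi(t)\ge\Bigl(\frac1\sigma-\frac1\tau\Bigr)\sum_y\max(t_y,0)+\frac1\tau\sum_y\max(-t_y,0)-C,\]
and $\Phi$ attains a minimum.

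At the minimum, differentiating with respect to $t_y$ gives $e^{t_y}v_y^*M^{-1}v_y=1/\tau$. So the vectors $u_y=(\tau e^{t_y})^{1/2}M^{-1/2}v_y$ have length one, and
\[\sum_yu_yu_y^*=\tau(I-M^{-1})\preceq\tau I.\]
Now let $\tau$ decrease to $\sigma$, and pass to a convergent subsequence of these families. The last assertion follows by taking traces.
\end{proof}

We call a model satisfying \eqref{eq:balanced} \emph{balanced}. If $\Pi$ is the orthogonal projection onto a subspace $E$, then \eqref{eq:balanced} gives
\begin{equation}\label{eq:proj}
\sum_{y\in Y}\|\Pi u_y\|^2\le\sigma\dim E.
\end{equation}

\section{Clusters in balanced models}\label{sec:clusters}

\subsection{Finding clusters}

Let $Y$ be $\sigma$-sparse in degree $D$, with a fixed balanced model.

\begin{definition}
A \emph{cluster} is a non-empty set $C\subseteq Y$ such that $|\ip{u_x}{u_y}|\ge\frac12$ for all $x,y\in C$.
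\end{definition}

By \eqref{eq:proj} with $E=\CC u_x$, a cluster has at most $4\sigma$ points. Evenly spread unit vectors are in general nearly orthogonal, and then all clusters are singletons. The central point of the paper is that, for vectors coming from polynomials, most points lie in clusters of nearly the maximum size.

\begin{prop}\label{prop:clusters}
For each $\eps\in(0,1)$ there is a constant $c=c(d,\eps)\in(0,1)$ such that $Y$ contains disjoint clusters, each with at least $c\sigma$ points, that cover all but fewer than $\eps\sigma h_Y(D)$ points of $Y$.
\end{prop}

\begin{proof}
Choose $j=j(d,\eps)$ so large that $2(3/4)^{j-1}\le\eps j^{-d}$, and put $c=\eps j^{-d}/2$. It suffices to find a cluster of size at least $c\sigma$ in any $R\subseteq Y$ with $|R|\ge\eps\sigma h_Y(D)$, since we can then remove clusters one at a time.

Let $G=\sum_{y\in R}u_y^{\otimes j}(u_y^{\otimes j})^*$. This matrix is positive semidefinite and has trace $|R|$. By \eqref{eq:model} and Lemma~\ref{lem:growth}, its rank is at most $j^dh_Y(D)$. The Cauchy--Schwarz inequality for its eigenvalues gives
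\[\sum_{x,y\in R}|\ip{u_x}{u_y}|^{2j}=\tr G^2\ge\frac{|R|^2}{j^dh_Y(D)}\ge2c\sigma|R|.\]
So some $x\in R$ satisfies $\sum_{y\in R}|\ip{u_x}{u_y}|^{2j}\ge2c\sigma$.

By \eqref{eq:proj}, we have $\sum_y|\ip{u_x}{u_y}|^2\le\sigma$. Hence the points $y$ with $|\ip{u_x}{u_y}|^2<3/4$ contribute at most $(3/4)^{j-1}\sigma\le c\sigma$ to the sum of $2j$-th powers. Every other point contributes at most one. Thus the set
\[C=\{y\in R:|\ip{u_x}{u_y}|^2\ge3/4\}\]
has at least $c\sigma$ points. For $y,z\in C$, splitting $u_y$ and $u_z$ into components parallel and orthogonal to $u_x$ gives $|\ip{u_y}{u_z}|\ge\frac34-\frac14=\frac12$. So $C$ is a cluster.
\end{proof}

\subsection{Meeting and crossing clusters}

\begin{lemma}\label{lem:meet}
For any $Z\subseteq Y$, the union of the clusters that meet $Z$ has at most $4\sigma h_Z(D)$ points.
\end{lemma}

\begin{proof}
Let $\Pi$ be the projection onto $\spn\{u_z:z\in Z\}$, which has dimension at most $h_Z(D)$. If $y$ shares a cluster with $z\in Z$, then $\|\Pi u_y\|\ge|\ip{u_y}{u_z}|\ge\frac12$. Now apply \eqref{eq:proj}.
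\end{proof}

This bound is useless for a hypersurface that contains much of $Y$. The next lemma has no such restriction, but it needs equality in \eqref{eq:balanced}. A \emph{box} in $Y_1\times\dots\times Y_k$ is a product of one cluster from each factor.

\begin{lemma}\label{lem:cross}
For $1\le i\le k$, let $Y_i$ be $\sigma_i$-sparse in degree $D_i$, with $|Y_i|=\sigma_ih_{Y_i}(D_i)$, and fix a balanced model of each. Let $f$ be a polynomial on $(\CC^d)^k$ of degree at most $b$. Then the union of the boxes crossed by $f$ has at most
\[4^k\,|Y_1|\cdots|Y_k|\sum_{i=1}^k\frac{db}{D_i+1}\]
points.
\end{lemma}

\begin{proof}
Let $Y$, $Z$, $\rho$ and $\theta$ be as in Lemma~\ref{lem:sep}, and put $\sigma=\prod_i\sigma_i$, so that $|Y|=\sigma\rho(Y)$. For $y=(y_1,\dots,y_k)\in Y$, let $w_y=u_{y_1}\otimes\dots\otimes u_{y_k}$. These are unit vectors in a space of dimension $\rho(Y)$. Define
\[A=\sum_{y\in Z}w_yw_y^*,\qquad A'=\sum_{y\in Y\setminus Z}w_yw_y^*.\]
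By the equality case of Proposition~\ref{prop:balance}, we have $A+A'=\sigma I$.

Consequently the space is the orthogonal sum of $\ker A$, $\ker A'$, and the span $E$ of the eigenvectors of $A$ with eigenvalues strictly between $0$ and $\sigma$. By Lemma~\ref{lem:sep},
\[\dim E=\rank A+\rank A'-\rho(Y)\le\rho(Z)+\rho(Y\setminus Z)-\rho(Y)\le\theta\rho(Y).\]

Let $\Pi$ be the projection onto $E$. If $x\in Z$ and $y\notin Z$, then $w_x\perp\ker A$ and $w_y\perp\ker A'$, so
\[\ip{w_x}{w_y}=\ip{\Pi w_x}{\Pi w_y}.\]
If $x$ and $y$ also lie in a common box, then the left side has modulus at least $2^{-k}$, so both $\Pi w_x$ and $\Pi w_y$ have length at least $2^{-k}$. Every point of a crossed box belongs to such a pair. The lemma follows, because
\[\sum_{y\in Y}\|\Pi w_y\|^2=\sigma\dim E\le\theta|Y|.\qedhere\]
\end{proof}

\section{Constructions}\label{sec:constr}

\subsection{Grids}

Let $P=\{1,\dots,g\}^d$ and $n=g^d$. Take any partition with part sizes as in Theorem~\ref{thm:reg}, where $s\ge2$. On each part, some coordinate takes at least $\max(2,s^{1/d})$ values. So each part is crossed by at least $s^{1/d}$ of the $dg$ polynomials $x_i-a$ with $1\le a\le g$. There are more than $r/2$ parts, so one of these polynomials crosses at least
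\[\frac{r\,s^{1/d}}{2dg}=\frac{r^{1-1/d}}{2d}\]
parts. Regarding it as a polynomial in the first of $k$ points shows that the exponent in Theorem~\ref{thm:reg} is optimal for every $k$.

Now suppose that $g\ge2D$, and take any partition satisfying (i) and (ii) of Theorem~\ref{thm:poly}. By the Schwartz--Zippel lemma, $|P_0|\le Dg^{d-1}\le n/2$. By the Loomis--Whitney inequality, $P_i$ meets at least $|P_i|^{1-e/d}=\Omega(|P_i|(D/g)^e)$ axis-parallel $e$-flats. Only $O(g^{d-e})$ such flats meet $P$, so one of them meets $\Omega(D^e)$ parts. Hence (iii) is optimal as well.

\subsection{Finite planes}

The $p^2$ points and $p^2$ non-vertical lines of the affine plane over $\mathbb F_p$ have $p^3$ incidences. So Theorem~\ref{thm:zar} fails in positive characteristic. Its deduction from Theorem~\ref{thm:reg} works over any field, so that theorem fails too. Lemmas~\ref{lem:growth} and~\ref{lem:sep} hold over every field, and it is the positive definite inner product that makes the difference.

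\section{The partition theorems}\label{sec:partition}

\subsection{Proof of the polynomial partitioning theorem}

Let $\ell=\max(0,\lfloor\log_2D\rfloor-1)$, so that $D/4<2^\ell\le D$. Put $\eps=2^{-d-1}$ and $c=c(d,\eps)$. We proceed in rounds $i=0,\dots,\ell-1$. At the start of round $i$, the set $R_i$ of unassigned points will satisfy $|R_i|\le2^{-di}n$. We begin with $R_0=P$, and we stop early if no points remain.

In round $i$, put
\[D_i=2^{\ell-i}-1,\qquad H=\binom{D_i+d}{d},\qquad\sigma=\frac{2|R_i|}{H}.\]
Since $H\ge2^{d(\ell-i)}/d!$, we have $\sigma\le2\,d!\,2^{-d\ell}n=O(n/D^d)$.

Choose $X\subseteq R_i$ to maximise $|X|-\sigma h_X(D_i)$. The empty set gives the value zero, so $h_X(D_i)\le|R_i|/\sigma=H/2$. Thus some non-zero polynomial $f_i$ of degree at most $D_i$ vanishes on $X$. We put $X$ into $P_0$.

Let $Y=R_i\setminus X$. For every $Y'\subseteq Y$, the choice of $X$ and subadditivity give
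\[|Y'|\le\sigma\bigl(h_{X\cup Y'}(D_i)-h_X(D_i)\bigr)\le\sigma h_{Y'}(D_i).\]
So $Y$ is empty or $\sigma$-sparse in degree $D_i$. In the latter case, take a balanced model of $Y$, and make each cluster from Proposition~\ref{prop:clusters} a part. The uncovered points of $Y$ form $R_{i+1}$, and
\[|R_{i+1}|\le\eps\sigma H=2^{-d}|R_i|,\]
as required.

The parts created in this round have between $c\sigma$ and $4\sigma$ points. Their number is therefore at most $H/(2c)=O(2^{d(\ell-i)})$. By Lemma~\ref{lem:meet} and \eqref{eq:chardin}, an irreducible variety $V$ of dimension $e$ meets at most
\[\frac4c\,h_{V\cap Y}(D_i)\le\frac4c\,2^{e(\ell-i)}\deg V\]
of them.

After the last round, at most $2^{-d\ell}n=O(n/D^d)$ points remain, and we make them one further part. The product of the $f_i$ vanishes on $P_0$ and has degree $\sum_iD_i\le D$. Summing the geometric series over the rounds shows that there are $O(D^d)$ parts, of which $V$ meets $O(D^e\deg V)$. This proves Theorem~\ref{thm:poly}.\hfill$\blacksquare$

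\subsection{Proof of the regularity theorem}

Let $c=c(d,\frac12)$. We again proceed in rounds, for as long as the set $R$ of unassigned points satisfies $|R|\ge s/c$.

In such a round, let $D\ge0$ be the largest integer with $(D+1)^d\le c|R|/s$. Then
\begin{equation}\label{eq:degree}
D+1\ge\tfrac12\bigl(c|R|/s\bigr)^{1/d}.
\end{equation}
Choose a non-empty $Y\subseteq R$ to maximise $\sigma=|Y|/h_Y(D)$. Then $Y$ is $\sigma$-sparse in degree $D$ and $|Y|=\sigma h_Y(D)$, as Lemma~\ref{lem:cross} requires. Comparing $Y$ with $R$ itself gives $\sigma\ge|R|/(D+1)^d\ge s/c$.

Fix a balanced model of $Y$. By Proposition~\ref{prop:clusters}, more than half of $Y$ is covered by disjoint clusters of size at least $c\sigma\ge s$. From each cluster we take as many disjoint parts of size exactly $s$ as possible, which uses at least half of the cluster. If $p$ is the number of parts created in this round, then
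\begin{equation}\label{eq:batch}
|Y|\le4ps.
\end{equation}
All other points remain unassigned.

When the process stops, fewer than $s/c$ points remain. We divide them arbitrarily into parts of size $s$, and add the final fewer than $s$ points to one existing part. Such a part exists because $n\ge s$. Call the $O(1)$ parts created or altered at this stage \emph{exceptional}. There are at most $r$ parts in all, so $O_k(r^{k-1})$ products involve an exceptional part.

In each round, $|R|/s$ decreases by $p$. By \eqref{eq:degree}, and since $d\ge2$,
\begin{equation}\label{eq:sum}
\sum_{\text{rounds}}\frac{p}{D+1}\le2c^{-1/d}\int_0^rx^{-1/d}\,dx=O(r^{1-1/d}).
\end{equation}

Now let $f$ be a polynomial on $(\CC^d)^k$ of degree at most $b$. Fix $k$ rounds, not necessarily distinct, with data $(Y_i,D_i,p_i)$ for $1\le i\le k$. Consider the products whose $i$-th factor is a non-exceptional part from the $i$-th of these rounds. They are disjoint, each has $s^k$ points, and each lies in a box of $Y_1\times\dots\times Y_k$. If $f$ crosses such a product, then it crosses the box. By Lemma~\ref{lem:cross} and \eqref{eq:batch}, the number of these products crossed by $f$ is at most
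\[16^k\,p_1\cdots p_k\sum_{i=1}^k\frac{db}{D_i+1}.\]
We sum this over all choices of $k$ rounds, using \eqref{eq:sum} and $\sum p\le r$. The total is $O_k(b\,r^{k-1}r^{1-1/d})$, which proves Theorem~\ref{thm:reg}.\hfill$\blacksquare$

\section{Incidence bounds}\label{sec:incidence}

With the partitions available, the remaining arguments follow the real ones in \cite{F,GK,TY}.

\subsection{Algebraic graphs}

\begin{proof}[Proof of Theorem~\ref{thm:zar}]
Let the vertex sets be $P\subset\CC^{d_1}$ and $Q\subset\CC^{d_2}$. Constants may depend on $b$ and $t$. Say that a vertex \emph{splits} a set on the other side if it is adjacent to some but not all of its members. In that case one of the defining polynomials, with this vertex substituted, crosses the set. Note also that a set of at least $t$ vertices is completely joined to fewer than $t$ vertices.

We first show that, for all $P'\subseteq P$ and $Q'\subseteq Q$, the number of edges between them satisfies
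\begin{equation}\label{eq:weak}
e(P',Q')=O\bigl(|P'||Q'|^{1-1/d_2}+|Q'|\bigr).
\end{equation}
This is clear if $|Q'|<t$. Otherwise, apply Theorem~\ref{thm:reg} to $Q'$ with $s=t$. Each vertex of $P'$ splits $O(|Q'|^{1-1/d_2})$ parts, each of size less than $2t$. The edges from vertices to the parts to which they are completely joined number at most $t|Q'|$. This proves \eqref{eq:weak}. The same bound holds with the two sides interchanged.

Put $r=(m^{d_2}/n)^{d_1/(d_1d_2-1)}$. If $r\le1$, then $m\le n^{1/d_2}$, and \eqref{eq:weak} gives $O(n)$ edges. If $r\ge m/t$, then $n=O(m^{1/d_1})$, and the interchanged bound gives $O(m)$ edges.

In the remaining case, apply Theorem~\ref{thm:reg} to $P$ with $s=\lfloor m/r\rfloor\ge t$. We obtain $O(r)$ parts $P_i$ of size $O(m/r)$. If $n_i$ vertices split $P_i$, then $\sum_in_i=O(nr^{1-1/d_1})$. Completely joined vertices account for at most $tm$ edges. By \eqref{eq:weak} and H\"older's inequality, the number of other edges is
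\[\sum_iO\Bigl(\frac mr\,n_i^{1-1/d_2}+n_i\Bigr)=O\Bigl(m\bigl(nr^{-1/d_1}\bigr)^{1-1/d_2}+nr^{1-1/d_1}\Bigr).\]
With our choice of $r$, both terms equal the main term of the theorem.
\end{proof}

Taking $d_1=d_2=2$ and projecting generically, we find that $m$ points and $n$ lines in $\CC^2$ or $\CC^3$ have
\begin{equation}\label{eq:szt}
O(m^{2/3}n^{2/3}+m+n)
\end{equation}
incidences.

\subsection{Lines in three-space}

We need a classical fact about flat points.

\begin{lemma}\label{lem:flat}
Let $S\subset\CC^3$ be an irreducible surface of degree $\Delta\ge2$. There is a polynomial of degree at most $3\Delta$ that does not vanish identically on $S$, but vanishes at every point lying on three lines of $S$.
\end{lemma}

\begin{proof}
Let $f$ be the irreducible polynomial defining $S$, and let $e_1,e_2,e_3$ be the standard basis. The vector fields $T_{ij}=(\partial_if)e_j-(\partial_jf)e_i$ span the tangent plane at each regular point, and vanish at each singular point. Consider the polynomials $T_{ij}^{\mathsf T}(\operatorname{Hess}f)T_{kl}$, which have degree at most $3\Delta$.

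All of them vanish at the singular points. At a regular point on three lines of $S$, the Hessian restricts to a binary quadratic form on the tangent plane with three pairwise independent zeros. This form is zero, so all the polynomials vanish there too.

If they all vanished identically on $S$, then near a regular point $S$ would be the graph of a holomorphic function whose second derivatives are zero. Then $S$ would be a plane, contrary to assumption.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lines}]
Let $I(P,L)$ denote the number of incidences between the set $P$ of points and the set $L$ of lines. We will find $P'\subseteq P$ and $L'\subseteq L$ with $|L'|\le n/2$ such that
\begin{equation}\label{eq:step}
I(P,L)\le I(P',L')+O\bigl(m^{1/2}n^{3/4}+m^{2/3}n^{1/2}+m^{2/3}n^{1/3}B^{1/3}+n+|P\setminus P'|\bigr).
\end{equation}
When we iterate this until no lines are left, the first four error terms decrease geometrically, and the last ones add up to at most $m$. Since $m^{2/3}n^{1/2}\le m^{1/2}n^{3/4}+m$, the theorem will follow.

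If $n<9$ or $m^2<n$, then \eqref{eq:szt} is $O(m+n)$, and we take $P'$ and $L'$ empty. Otherwise, apply Theorem~\ref{thm:poly} with
\[D=\bigl\lfloor\min\bigl(m^{1/2}n^{-1/4},\ n^{1/2}/3\bigr)\bigr\rfloor\ge1.\]
Each line meets $O(D)$ of the $O(D^3)$ parts $P_i$ with $i\ge1$. Applying \eqref{eq:szt} in each part, and then H\"older's inequality, gives
\[I(P\setminus P_0,L)=O\bigl(m^{2/3}n^{2/3}D^{-1/3}+nD+|P\setminus P_0|\bigr).\]
We will choose $P'\subseteq P_0$, so this is within the error allowed in \eqref{eq:step}.

The set $P_0$ lies on a union of irreducible surfaces $S_1,S_2,\dots$, whose degrees $\Delta_j$ add up to at most $D$. Assign each point of $P_0$, and each line lying on one of these surfaces, to the first surface containing it. Suppose that a point assigned to $S_j$ lies on a line not assigned to $S_j$. Then the line is not contained in $S_j$, since otherwise both would lie on an earlier surface. So there are at most $nD$ incidences of this kind.

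Let $m_j$ points and $n_j$ lines be assigned to $S_j$. If $S_j$ is a plane, then $n_j\le B$. By \eqref{eq:szt} and H\"older's inequality, the planes contribute
\[\sum_{j:\,\Delta_j=1}O\bigl(B^{1/3}m_j^{2/3}n_j^{1/3}+m_j+n_j\bigr)=O\Bigl(m^{2/3}n^{1/3}B^{1/3}+n+\sum_{j:\,\Delta_j=1}m_j\Bigr).\]

For each $S_j$ that is not a plane, let $g_j$ be the polynomial from Lemma~\ref{lem:flat}. Among the points and lines assigned to $S_j$, put into $P'$ the points that lie on at least three of these lines, and put into $L'$ the lines on which $g_j$ vanishes identically. By B\'ezout's theorem,
\[|L'|\le\sum_j3\Delta_j^2\le3D^2\le n/2.\]
Each of the other points assigned to $S_j$ lies on at most two of these lines. Each of the other lines assigned to $S_j$ contains at most $3D$ zeros of $g_j$. So these surfaces contribute at most $I(P',L')+2|P\setminus P'|+3Dn$ incidences, and \eqref{eq:step} follows.
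\end{proof}

\subsection{Circles}

\begin{proof}[Proof of Theorem~\ref{thm:circles}]
We identify a circle with its coefficient vector $(a_1,a_2,a_3)\in\CC^3$. Passing through a given point is then a polynomial condition of degree one. The difference of the equations of two circles is linear or constant, so two circles share at most two points.

For (i), suppose that $M$ circles each contain at least $k$ points of $P$. Their incidence graph with $P$ has no $K_{3,3}$. Theorem~\ref{thm:zar}, with $d_1=2$ and $d_2=3$, gives
\[kM=O(n^{3/5}M^{4/5}+n+M).\]
If $k$ exceeds a suitable constant, this gives $M=O(n^3/k^5+n/k)$. For smaller $k$ we use $M\le\binom n3$.

For (ii), let $X\subset\CC^3$ be the set of $4$-point circles, and let $\eta>0$ be small in terms of $\delta$. Put $s=\lceil(\eta N)^3\rceil$, which is at most $|X|$ provided that $\eta^3\le\delta$. Apply Theorem~\ref{thm:reg} to $X$, with $r=|X|/s$. There are more than $r/2$ parts, and the polynomial corresponding to each point of $P$ crosses $O(r^{2/3})$ of them. Hence some part $X'$ is crossed by the polynomials of only
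\[O(nr^{-1/3})=O\bigl(\delta^{-1/3}(\eta N+1)\bigr)\]
points.

Any other point of $P$ lies on all the circles of $X'$ or on none of them, and at most four points lie on all. So if $\eta$ is small and $N$ is large in terms of $\delta$, the circles of $X'$ together contain at most $N$ points of $P$. There are at least $\eta^3N^3$ of these circles, as required.

For $3$-point lines, choose coordinates in which none of them is vertical. Identify the line $y=a_1x+a_2$ with $(a_1,a_2)\in\CC^2$, and repeat the argument with $s=\lceil(\eta N)^2\rceil$.
\end{proof}

\end{document}
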